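\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\dbm}{d_{\mathcal{BM}}}

\begin{document}

\title{The homothety conjecture for floating bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a stable form of the homothety conjecture for all convex bodies in $\R^n$, provided the fraction of volume cut off is below a constant depending only on $n$. We prove the conjecture for every fraction for origin-symmetric planar bodies and origin-symmetric bodies of revolution. For the latter we also solve the fifth Busemann--Petty problem.
\end{abstract}

\maketitle

\section{Introduction}
We work in $\R^n$, $n\ge2$, with unit ball $B$, volume $V$ and Banach--Mazur distance $\dbm$. The support function and the curvature function of a convex body $K$ are $h_K$ and $f_K$, and $K^\ast$ is the polar body.

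Equality in the Blaschke--Santal\'o inequality is governed by a rigidity theorem: only ellipsoids have $h_Kf_K^{1/(n+1)}$ constant. Ivaki \cite{Iv} derived his planar stability estimate for that inequality from a quantitative form of this theorem. He used that a smooth origin-symmetric planar body with $m\le h_Kf_K^{1/3}\le M$ satisfies $\dbm(K,B)\le (M/m)^{3/2}$. (For recent progress on the stability of the inequality itself, see \cite{BPS}.)

The rigidity theorem is the infinitesimal case of a non-local problem. The \emph{floating body} $K_\delta$ is what remains of $K$ after all open caps of volume $\delta$ are removed. If $K$ is smooth and positively curved, then $1-h_{K_\delta}/h_K$ is asymptotically proportional to $\delta^{2/(n+1)}/(h_Kf_K^{1/(n+1)})$ as $\delta\to0$. The \emph{homothety conjecture} of Sch\"utt and Werner \cite{SW} asserts that if $K_\delta$ is homothetic to $K$ for one value of $\delta$, then $K$ is an ellipsoid. We prove the following three theorems, none of which assumes any regularity.

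\begin{thmx}\label{A}
There are $\delta_0,\gamma>0$, depending only on $n$, with the following property. If $K$ is a convex body in $\R^n$, $0<\delta<\delta_0V(K)$, and
\[\lambda'K\subseteq K_\delta\subseteq\lambda K\]
for some $0<\lambda'\le\lambda<1$, then
\[\dbm(K,B)\le 1+\gamma\,\frac{\lambda-\lambda'}{1-\lambda}.\]
In particular, if $K_\delta$ is homothetic to $K$, then $K$ is an ellipsoid.
\end{thmx}

\begin{thmx}\label{B}
Let $K\subset\R^2$ be an origin-symmetric convex body. If $K_\delta$ is homothetic to $K$ for some $0<\delta<V(K)/2$, then $K$ is an ellipse.
\end{thmx}

\begin{thmx}\label{C}
Let $n\ge3$ and let $K\subset\R^n$ be an origin-symmetric convex body of revolution. Each of the following conditions implies that $K$ is an ellipsoid:
\begin{enumerate}
\item[(i)] $K_\delta$ is homothetic to $K$ for some $0<\delta<V(K)/2$;
\item[(ii)] $h_K(u)\,V_{n-1}(K\cap u^\perp)$ is constant on $\Sp$.
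\end{enumerate}
\end{thmx}

Sch\"utt and Werner \cite{SW} proved the conjecture under the assumption that homothety holds along a sequence $\delta_j\to0$. Stancu \cite{St1,St2} and Werner and Ye \cite{WY} treated sufficiently smooth bodies for $\delta$ below a threshold that depends on $K$, and \cite{WY} also settles the unit balls of $\ell_p^n$. A threshold depending on $K$ leaves room for a counterexample at any given fraction $\delta/V(K)$. Theorem \ref{A} excludes counterexamples on a whole interval of fractions.

In the plane, Alfonseca, Nazarov, Ryabogin, Stancu and Yaskin \cite{ANRSY} proved the conjecture for origin-symmetric bodies close to the disk. They also constructed non-symmetric counterexamples, with fractions accumulating at $1/2$. Thus some restriction on $\delta$ is needed in Theorem \ref{A}, and symmetry is needed in Theorem \ref{B}.

Condition (ii) is the limit of the homothety condition as $\delta\to V(K)/2$. Whether it characterizes ellipsoids among origin-symmetric bodies is the fifth Busemann--Petty problem \cite{BP}, which was solved near the ball in \cite{ANRY}.

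The linear rate in Theorem \ref{A} is optimal. To see this, fix $\delta$ and take $h_K=1+sY$, where $Y$ is a spherical harmonic of degree four and $s\to0$. Letting instead $\delta\to0$ extends the estimate from \cite{Iv}, with an unspecified constant, to all dimensions and to non-symmetric bodies.

\begin{corollary}\label{cor}
If $K\subset\R^n$ is of class $\mathcal C^2_+$ and $0<m\le h_Kf_K^{1/(n+1)}\le M$, then $\dbm(K,B)\le1+\gamma(M/m-1)$.
\end{corollary}

The constants $\delta_0,\gamma$ come from a compactness argument and are not explicit. We do not settle the conjecture for general origin-symmetric bodies when $n\ge3$ and $\delta$ is not small.

The first step in the proof of Theorem \ref{A}, a passage to the equation $h_K^{n+1}f_K=\mathrm{const}$, is in the spirit of \cite{SW}. The main point is the second step. There the Minkowski inequality, applied to caps, shows that the support function is a subsolution of a linear equation, while the radial function turns out to be almost a supersolution of the same equation. These two facts replace regularity theory. Theorem \ref{B} is proved by a Sturm-type count of the critical points of quadratic forms on $\partial K$, and Theorem \ref{C} by a Perron--Frobenius argument.

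\section{Background material}
Our general reference is \cite{Sch}. We write $\rho_K$ for the radial function, $S_K$ for the surface area measure and $\sigma$ for the Lebesgue measure on $\Sp$. The Minkowski inequality reads
\begin{equation}\label{mink}
\frac1n\int h_L\,dS_K\ge V(K)^{\frac{n-1}n}V(L)^{\frac1n}.
\end{equation}
At almost every $u\in\Sp$ the function $h_K$ is twice differentiable. The determinant $F(u)$ of $\nabla^2h_K+h_KI$ is the density of the absolutely continuous part of $S_K$. Likewise, at almost every $x\in\partial K$ there are a unique outer normal $\nu(x)$ and a second fundamental form, whose determinant we denote by $\kappa(x)$. By Hug \cite{Hug},
\begin{equation}\label{hug}
\int_{\partial K}\kappa^{\frac1{n+1}}\,d\mathcal H^{n-1}=\int_{\Sp}F^{\frac n{n+1}}\,d\sigma .
\end{equation}
The rigidity theorem is used in the following form, which includes Caffarelli's regularity theory; see \cite{Pe} and \cite[Section 10.5]{Sch}.

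\begin{theorem}\label{petty}
If $h_K>0$ and $dS_K=c\,h_K^{-(n+1)}d\sigma$ for a constant $c$, then $K$ is an origin-centered ellipsoid.
\end{theorem}

Given $K$ and $\delta$, define $q(u)$ by $V(K\cap\{\langle y,u\rangle\ge q(u)\})=\delta$. The function $q$ is continuous on $\Sp$, and
\[K_\delta=\bigcap_{u\in\Sp}\{y:\langle y,u\rangle\le q(u)\}\subset\operatorname{int}K.\]
Hence $h_{K_\delta}\le q$, and every $y\notin\operatorname{int}K_\delta$ satisfies $\langle y,v\rangle\ge q(v)$ for some $v$. The floating body is monotone in $K$, and $(\Phi K)_{|\det\Phi|\delta}=\Phi K_\delta$ for invertible affine maps $\Phi$.

If $L$ is of class $\mathcal C^2_+$, its cap with outer normal $u$ and height $t$ has volume
\begin{equation}\label{cap}
(b_n+o(1))\,t^{\frac{n+1}2}f_L(u)^{\frac12}\qquad(t\to0),
\end{equation}
uniformly in $u$, where $b_n>0$ depends only on $n$. In the situation of Corollary \ref{cor} we may therefore choose $\lambda',\lambda$ with $\lambda'h_K\le q\le\lambda h_K$ and $(1-\lambda')/(1-\lambda)\to M/m$ as $\delta\to0$. So the corollary follows from Theorem \ref{A}.

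\begin{theorem}[Meyer, Reisner \cite{MR}]\label{mr}
If $K$ is origin-symmetric and $0<\delta<V(K)/2$, then $h_{K_\delta}=q$.
\end{theorem}

The next lemma is Dupin's classical observation.

\begin{lemma}\label{dupin}
Let $K$ be origin-symmetric and $K_\delta=\lambda K$ with $0<\lambda<1$. If a hyperplane $H$ supports $K$ at $x$, then $\lambda x$ is the centroid of $K\cap\lambda H$. In particular, $K$ is strictly convex.
\end{lemma}
\begin{proof}
Every hyperplane through $\lambda x\in K_\delta$ cuts off volume at least $\delta$. By Theorem \ref{mr}, $\lambda H$ cuts off exactly $\delta$. So the first variation of this volume under rotations about $\lambda x$ vanishes, which is the assertion about the centroid. Consequently $H$ determines $x$.
\end{proof}

We also need an averaging operator on the sphere. Let $\lambda=1-\varepsilon\in(\frac12,1)$ and $E(u)=\{v\in\Sp:\langle u,v\rangle\ge\lambda\}$. Let $D$ be the volume of the cap $B\cap\{\langle y,u\rangle\ge\lambda\}$ and $A$ the $(n-1)$-volume of its base. The cone over this base with apex $0$ has volume $T=\lambda A/n$. Thus $\sigma(E(u))=n(D+T)$, and $a:=D/T$ is comparable to $\varepsilon$. Put
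\[Pg(u)=\frac1{\sigma(E(u))}\int_{E(u)}g\,d\sigma,\qquad \mathcal L=\frac{(1+a)P-I}{a}.\]
Both operators are self-adjoint and fix the constants.

\begin{lemma}\label{heat}
As $\varepsilon\to0$, $\mathcal Lg\to g+\Delta g/(2n)$ uniformly for every smooth $g$. Moreover, if $\tau>0$ is fixed and $k=\lceil\tau/a\rceil$, then $P^k\to e^{\tau\Delta/(2n)}$ in the norm of operators from $L^2$ to $L^\infty$.
\end{lemma}
\begin{proof}
Let $G_l$ be the Legendre polynomial of degree $l$ in dimension $n+2$, with $G_l(1)=1$. By the divergence theorem on $E(u)$, the operator $P$ multiplies spherical harmonics of degree $l\ge1$ by
\[p_l=\frac{A}{\sigma(E(u))}\,G_{l-1}(\lambda).\]
In particular $p_2=1/(1+a)$. By Taylor's formula, $Pg-g=\mu_\varepsilon\Delta g+o(\varepsilon)$ with $\mu_\varepsilon$ independent of $g$, and the value of $p_2$ gives $\mu_\varepsilon=a/(2n)+o(a)$. This proves the first claim. It also shows that $p_l^k\to e^{-\tau l(l+n-2)/(2n)}$ for each $l$.

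Laplace's formula states that $G_l(\lambda)=\mathbb E(\lambda+i\sqrt{1-\lambda^2}X)^l$, where $X$ is a coordinate of a uniform point of $\mathbb S^n$. Hence
\[|G_l(\lambda)|\le\mathbb E\,e^{-l\varepsilon(1-X^2)/2}\le(1+l\varepsilon)^{-b}\]
for some $b=b(n)>0$. Indeed, the function $s\mapsto\mathbb Ee^{-s(1-X^2)/2}$ is decreasing, has negative derivative at $0$, and is $O(1/s)$ at infinity.

Since $A\le\sigma(E(u))$, we get $|p_l|^k\le(1+(l-1)\varepsilon)^{-b'\tau/\varepsilon}$ with $b'=b'(n)>0$. This bound is increasing in $\varepsilon$. So for all sufficiently small $\varepsilon$ the numbers $|p_l|^k$ are dominated by a single sequence that decays like any prescribed power of $l$. The second claim follows by dominated convergence in the spherical harmonic expansion of the kernel.
\end{proof}

\section{Proof of Theorem \ref{A}}
The last assertion follows from the first by placing the origin at the center of homothety. Note that $\lambda'K\subseteq K_\delta\subset\operatorname{int}K$ forces $h_K>0$.

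Suppose that the first assertion is false. Then for each $j$ there are $K_j$, $\delta_j<V(K_j)/j$ and $\lambda'_j\le\lambda_j$ satisfying the hypothesis, such that
\begin{equation}\label{contra}
\dbm(K_j,B)>1+j\eta_j,\qquad\text{where}\quad \varepsilon_j=1-\lambda_j,\quad\eta_j=\frac{\lambda_j-\lambda_j'}{\varepsilon_j}.
\end{equation}
John's theorem gives $\eta_j\to0$. We write $h_j,\rho_j,q_j$ for the functions associated with $K_j$ and $\delta_j$, so that
\begin{equation}\label{lower}
\lambda_j'h_j\le q_j .
\end{equation}
We pass to subsequences freely, and $C$ denotes constants that depend only on $n$.

\subsection*{Step 1: the bodies converge to an ellipsoid}
After a linear map, $K_j$ contains a unit ball and lies in the concentric ball of radius $n$. We may then assume that $K_j$ converges to a convex body $K\ni0$, with support function $h$. Since $\delta_j\to0$, we have $V((K_j)_{\delta_j})\to V(K)$, and therefore $\varepsilon_j\to0$. Set $t_j=\delta_j\varepsilon_j^{-(n+1)/2}$.

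Let $h$ be twice differentiable at $u$, let $R=\nabla^2h(u)+h(u)I$, and let $s>0$. Choose an ellipsoid $L$ such that $h_L$ agrees with $h$ to first order at $u$ and $\nabla^2h_L(u)+h_L(u)I=R+sI$. Then $h-h_L$ has a strict local maximum at $u$.

Hence there are a neighborhood $U$ of $u$, points $u_j\to u$ and translates $L_j$ of $L$ such that $h_j\le h_{L_j}$ on $U$, with equality at $u_j$. The convex set $\bigcap_{v\in U}\{\langle y,v\rangle\le h_{L_j}(v)\}$ contains $K_j$, and its small caps with normal $u_j$ are caps of $L_j$. By \eqref{lower}, the cap of $K_j$ with normal $u_j$ and height $(1+\eta_j)\varepsilon_jh_j(u_j)$ has volume at least $\delta_j$. Using \eqref{cap} and then letting $s\to0$, we obtain
\begin{equation}\label{s1}
\limsup t_j^2\le b_n^2\,h(u)^{n+1}F(u).
\end{equation}
In particular, we may assume that $t_j\to t<\infty$.

Next let $x\in\partial K$ be a point with second fundamental form $\mathrm{II}$, and let $s>0$. There is an ellipsoid $L\subset K$ with $L\cap\partial K=\{x\}$ whose second fundamental form at $x$ is $\mathrm{II}+sI$. Let $L_j$ be the largest dilate of $L$ about its center that lies in $K_j$. Then $L_j\to L$, and $L_j$ touches $\partial K_j$ with a common normal $v_j\to\nu(x)$.

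We have $(L_j)_{\delta_j}\subseteq(K_j)_{\delta_j}\subseteq\lambda_jK_j$, and every supporting hyperplane of $(L_j)_{\delta_j}$ cuts off volume $\delta_j$ from the ellipsoid $L_j$. So the cap of $L_j$ with normal $v_j$ and height $\varepsilon_jh_j(v_j)$ has volume at most $\delta_j$. As before,
\begin{equation}\label{s2}
t^2\kappa(x)\ge b_n^2\langle x,\nu(x)\rangle^{n+1}.
\end{equation}
In particular $t>0$. Put $c_0=b_n^2/t^2$.

By \eqref{s1}, $h^{-(n+1)}\le c_0F$ almost everywhere, so $h^{-(n+1)}$ is integrable. As $h$ is Lipschitz, this forces $h>0$. Furthermore,
\begin{equation}\label{chain}
nV(K^\ast)=\int h^{-n}d\sigma\le c_0\int hF\,d\sigma\le c_0\int h\,dS_K=c_0nV(K).
\end{equation}
On the other hand, \eqref{s2}, \eqref{hug} and H\"older's inequality give
\[c_0^{\frac1{n+1}}nV(K)\le\int F^{\frac n{n+1}}d\sigma\le(nV(K))^{\frac n{n+1}}(nV(K^\ast))^{\frac1{n+1}},\]
that is, $c_0V(K)\le V(K^\ast)$. Thus equality holds throughout \eqref{chain}, and $dS_K=c_0^{-1}h^{-(n+1)}d\sigma$. By Theorem \ref{petty}, $K$ is an origin-centered ellipsoid.

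Now replace each $K_j$ by a linear image for which
\[d_j=\|h_j-1\|_\infty\]
is minimal. Then $d_j\to0$. Since $\dbm(K_j,B)\le(1+d_j)/(1-d_j)$, inequality \eqref{contra} shows that $d_j>0$ and $\eta_j=o(d_j)$. Also $1-d_j\le\rho_j\le h_j\le1+d_j$.

\subsection*{Step 2: two inequalities}
In this step we omit the index $j$. We use the notation of Lemma \ref{heat} with $\lambda=\lambda_j$, and put $c=(\delta/D)^{1/n}$.

Fix $u$ and apply \eqref{mink} to the caps $B\cap\{\langle y,u\rangle\ge\lambda\}$ and $K\cap\{\langle y,u\rangle\ge\lambda'h(u)\}$. The surface area measure of the first is $\sigma|_{E(u)}$ plus an atom of mass $A$ at $-u$. The second has volume at least $\delta$, by \eqref{lower}. Its support function is at most $h$, and is at most $-\lambda'h(u)$ at $-u$. Therefore
\[(D+T)Ph(u)-\frac{\lambda'}{\lambda}\,T\,h(u)\ge Dc .\]
Since $1-\lambda'/\lambda=\eta\varepsilon/\lambda\le C\eta a$, we obtain
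\begin{equation}\label{sub}
\mathcal Lh\ge c-C\eta .
\end{equation}

Now fix $\theta\in\Sp$ and let $x=\rho(\theta)\theta$. As $\lambda x\notin\operatorname{int}K_\delta$, there is $v\in\Sp$ with
\[\lambda\langle x,v\rangle\ge q(v)\ge\lambda'h(v).\]
Let $\beta$ be the angle between $\theta$ and $v$. Then $\rho(\theta)\cos\beta\ge h(v)-2\eta$, so
\begin{equation}\label{tilt}
\bigl(h(\theta)-\rho(\theta)\bigr)+\rho(\theta)(1-\cos\beta)\le h(\theta)-h(v)+2\eta .
\end{equation}
Both terms on the left are non-negative. In particular $\beta\le C_0\sqrt d$ for an absolute constant $C_0\ge1$. Define
\[\psi=\frac{h-1}d,\qquad \omega(\theta)=\frac{2\eta}d+\max\{|\psi(\theta)-\psi(\theta')|:\operatorname{dist}(\theta,\theta')\le C_0\sqrt d\}.\]
Then $\omega\le3$, and \eqref{tilt} gives
\begin{equation}\label{osc}
0\le h(\theta)-\rho(\theta)\le d\,\omega(\theta),\qquad\beta^2\le Cd\,\omega(\theta).
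\end{equation}

Let $\Gamma$ be the infinite cone over $E(\theta)$. Then $V(K\cap\Gamma)=(D+T)P(\rho^n)(\theta)$. The part of $K\cap\Gamma$ where $\langle y,v\rangle\ge\lambda\langle x,v\rangle$ has volume at most $\delta$. The rest lies in the oblique cone $\Gamma\cap\{\langle y,v\rangle\le\lambda\langle x,v\rangle\}$. Write $\lambda=\cos\alpha$ and $v=(\theta+w)\cos\beta$ with $w\perp\theta$. The volume of the oblique cone is
\[\frac{(\lambda\rho(\theta))^n}{n}\int_{z\perp\theta,\ |z|\le\tan\alpha}\frac{dz}{(1+\langle z,w\rangle)^n}\le T\rho(\theta)^n(1+Ca\beta^2),\]
because the term linear in $z$ integrates to zero. Together with \eqref{osc}, this yields
\begin{equation}\label{super}
\mathcal L(\rho^n)\le c^n+Cd\,\omega .
\end{equation}

\subsection*{Step 3: linearization}
Put $\chi_j=(\rho_j^n-1)/(nd_j)$. The functions $\psi_j,\chi_j$ are uniformly bounded, and by \eqref{osc},
\begin{equation}\label{comp}
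-Cd_j\le\psi_j-\chi_j\le\omega_j+Cd_j .
\end{equation}
Integrating \eqref{sub} and \eqref{super} over the sphere shows that $|c_j-1|\le Cd_j$. We may assume that $(c_j-1)/d_j\to\mu$. The two inequalities become
\begin{equation}\label{two}
\mathcal L_j\psi_j\ge\mu-o(1),\qquad\mathcal L_j\chi_j\le\mu+o(1)+C\omega_j .
\end{equation}
In particular $\psi_j\le P_j\psi_j+Ca_j$ and $\chi_j\ge P_j\chi_j-Ca_j$. Fix $\tau>0$ and iterate these inequalities $k_j=\lceil\tau/a_j\rceil$ times. For large $j$,
\begin{equation}\label{iter}
\psi_j\le P_j^{k_j}\psi_j+C\tau,\qquad\chi_j\ge P_j^{k_j}\chi_j-C\tau .
\end{equation}

We may assume that $\psi_j$ converges weakly in $L^2$ to a function $\psi_\infty$. By Lemma \ref{heat}, $P_j^{k_j}\psi_j\to e^{\tau\Delta/(2n)}\psi_\infty$ uniformly. The functions $\psi_j$ and $P_j^{k_j}\psi_j$ have the same integral, so \eqref{iter} implies $\|\psi_j-P_j^{k_j}\psi_j\|_1\le C\tau$. Since $\tau$ is arbitrary, $\psi_j\to\psi_\infty$ in $L^1$.

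We claim that $\omega_j\to0$ in $L^1$. Since $|\nabla h_j|^2+h_j^2\le(1+d_j)^2$, the function $\psi_j$ is $2d_j^{-1/2}$-Lipschitz. Suppose that $|\psi_j(\theta')-\psi_j(\theta)|=t$ with $\operatorname{dist}(\theta,\theta')\le C_0\sqrt{d_j}$. Then $|\psi_j-\psi_j(\theta)|\ge t/2$ on the geodesic ball of radius $t\sqrt{d_j}/4$ about $\theta'$. Hence $t^n$ is at most $C$ times the average of $|\psi_j-\psi_j(\theta)|$ over the geodesic ball of radius $2C_0\sqrt{d_j}$ about $\theta$. This average tends to $0$ in $L^1(d\theta)$, because $\psi_j$ converges in $L^1$. As $\eta_j/d_j\to0$, the claim follows.

By \eqref{comp}, $\chi_j\to\psi_\infty$ in $L^1$ as well. Test both inequalities in \eqref{two} against smooth non-negative functions and apply Lemma \ref{heat}. This gives
\[\psi_\infty+\frac1{2n}\Delta\psi_\infty=\mu\]
in the sense of distributions. So $\psi_\infty-\mu$ is a spherical harmonic of degree two, and $\psi_\infty(\theta)=\langle N\theta,\theta\rangle$ for a symmetric matrix $N$.

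Both $P_j^{k_j}\psi_j$ and $P_j^{k_j}\chi_j$ converge uniformly to $e^{\tau\Delta/(2n)}\psi_\infty=\psi_\infty+O(\tau)$. Therefore \eqref{iter} and the first inequality in \eqref{comp} show that $\psi_j\to\psi_\infty$ uniformly. With $\Phi_j=I-d_jN$ we conclude that
\[h_{\Phi_jK_j}(\theta)=h_j(\Phi_j\theta)=1+d_j\bigl(\psi_\infty(\theta)-\langle N\theta,\theta\rangle\bigr)+o(d_j)=1+o(d_j)\]
uniformly in $\theta$. This contradicts the minimality of $d_j$, and Theorem \ref{A} is proved.\qed

\section{Proof of Theorem \ref{B}}
By symmetry, $K_\delta=\lambda K$ with $0<\lambda<1$. By Lemma \ref{dupin}, $K$ is strictly convex, and every chord of $K$ that supports $\lambda K$ is bisected by the point of contact.

We first show that $\partial K$ is of class $\mathcal C^1$. Suppose that $z\ne0$ is the midpoint of a chord $[z-w,z+w]$. By symmetry, $w+[-z,z]$ and $-w+[-z,z]$ are also chords. A strictly convex planar body has at most two chords of a given direction and length, so $z$ determines $\pm w$. Taking $z\in\lambda\,\partial K$, we see that $\lambda K$ has only one supporting line at $z$.

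Let $e(x)$ be the positively oriented unit tangent at $x\in\partial K$. The chord tangent to $\lambda K$ at $\lambda x$ has endpoints
\[y_\pm(x)=\lambda x\pm\ell(x)e(x),\qquad\ell(x)>0.\]
Each point of $\partial K$ lies on exactly one forward and one backward tangent ray of $\lambda K$. So $y_+$ and $y_-$ are orientation-preserving homeomorphisms of $\partial K$. They descend to the circle $\mathbb T=\partial K/\{\pm1\}$. On this circle $y_+(x)\ne y_-(x)$, since the chord does not pass through the origin.

For a quadratic form $Q$, let $f_Q$ be the function it induces on $\mathbb T$. Its derivative with respect to arc length is $f_Q'(x)=2Q(x,e(x))$, where $Q(\cdot,\cdot)$ is the associated bilinear form. Hence
\begin{equation}\label{key}
f_Q(y_+(x))-f_Q(y_-(x))=2\lambda\ell(x)f_Q'(x).
\end{equation}
We let $Q$ range over the unit sphere $\Sigma$ in the three-dimensional space of quadratic forms, and call $Q$
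\begin{itemize}
\item \emph{generic} if $f_Q$ is not constant on any arc;
\item \emph{unimodal} if there are no points $x_1,x_2,x_3,x_4$ in cyclic order on $\mathbb T$ with $\min\{f_Q(x_1),f_Q(x_3)\}>\max\{f_Q(x_2),f_Q(x_4)\}$.
\end{itemize}
Unimodality is a closed condition. If $f_Q$ is constant on an arc, then by homogeneity the constant is non-zero and the arc determines $Q$ up to sign. So only countably many $Q\in\Sigma$ are not generic, and the generic forms make up a dense connected subset of $\Sigma$.

\begin{lemma}\label{open}
A generic unimodal form has a neighborhood consisting of unimodal forms.
\end{lemma}
\begin{proof}
Let $Q$ be generic and unimodal, and write $f=f_Q$. A minimum point and a maximum point of $f$ split $\mathbb T$ into open arcs $J_+$ and $J_-$, on which $f$ is strictly increasing and strictly decreasing, respectively.

Suppose that $f'(x)=0$. By \eqref{key}, $f$ takes the same value at the distinct points $y_\pm(x)$. So one of them lies in $J_+$ and the other in $J_-$. The left side of \eqref{key} is then strictly monotone near $x$, and therefore $f'$ changes sign at $x$. It follows that $f'$ vanishes only at the two extremal points $x_1,x_2$. Consequently $f'$ does not vanish on $J_+\cup J_-$, and
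\[f'(y_+(x_i))\,f'(y_-(x_i))<0,\qquad i=1,2.\]

Choose disjoint closed arcs $U_i$, with $x_i$ in the interior of $U_i$, on which this strict inequality persists. If $\tilde Q$ is close to $Q$, the inequality also holds for $f_{\tilde Q}$ on $U_1\cup U_2$, and $f'_{\tilde Q}$ has no zeros outside $U_1\cup U_2$. The left side of \eqref{key} for $\tilde Q$ is strictly monotone on each $U_i$, so $f_{\tilde Q}'$ has at most one zero there. Thus $f_{\tilde Q}$ has only two critical points, and $\tilde Q$ is unimodal.
\end{proof}

The square of a non-zero linear functional is generic and unimodal. By Lemma \ref{open} and connectedness, all generic forms are unimodal. By density, all forms are unimodal.

Consider the image of $\mathbb T$ under the map $y\mapsto(y_1^2,y_1y_2,y_2^2)$. If it contained four affinely independent points, we could prescribe the values of $f_Q+\mathrm{const}$ at the corresponding four points of $\mathbb T$. Choosing the values $1,0,1,0$ in cyclic order would contradict unimodality. So the image lies in an affine plane. This means that a non-zero quadratic form is constant on $\partial K$, and hence $K$ is an ellipse.\qed

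\section{Proof of Theorem \ref{C}}
Both conditions are linearly invariant, so we may write
\[K=\{(z,y)\in\R\times\R^{n-1}:|z|\le1,\ |y|\le r(z)\},\]
where $r$ is even and concave and $r(0)=1$. Put $w=-rr'$ and $R(z)=w(z)/z$. It suffices to show that $R$ is constant almost everywhere on $(0,1)$ and that $r(1)=0$.

For $s>0$ let $H(s)=\max_z(r(z)+sz)$. In both cases we shall see that the maximum is attained at a single point $z_s>0$. Set
\[r_s=r(z_s),\qquad g(s)=\frac{s\,r_s}{z_s}.\]
Then $g$ is continuous, and $R(z)=g(-r'(z))$ whenever $r'(z)$ exists and is negative. The idea is to express $g(s)$ as an average of $R$:
\begin{equation}\label{avg}
g(s)=\frac{\int k_s\,w\,dz}{\int k_s\,z\,dz}=\int R\,d\pi_s,\qquad d\pi_s=\frac{k_s\,z\,dz}{\int k_s\,z\,dz}.
\end{equation}
Here $k_s\ge0$ and the integrals are over $(0,1)$.

\subsection*{Condition (i)}
Let $K_\delta=\lambda K$. By Lemma \ref{dupin}, $r$ is strictly concave and $r(1)=0$. Put
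\[t=\lambda H(s),\qquad m(z)=r(z)^2-(t-sz)^2,\qquad p=m_+^{(n-2)/2}.\]
The $z$-marginal of the section $K\cap\{sz+y_1=t\}$ has density proportional to $p$. So Lemma \ref{dupin} gives
\[\int_{-1}^1zp=\lambda z_s\int_{-1}^1p,\qquad\int_{-1}^1(t-sz)p=\lambda r_s\int_{-1}^1p.\]
The identity $\int_{-1}^1(m_+^{n/2})'=0$ says that $\int wp=s\int(t-sz)p$. The functions $w$ and $z$ are odd, so we obtain \eqref{avg} with $k_s(z)=p(z)-p(-z)$.

Since $m(z)-m(-z)=4tsz$, the kernel $k_s$ is non-negative on $(0,1)$, and it is positive exactly on the open interval $J_s=\{z\in(0,1):m(z)>0\}$. In particular $z_s>0$. The interval $J_s$ contains $\lambda z_s$, the $z$-coordinate of the centroid of the section.

As $s\to\infty$, the interval $J_s$ shrinks to the point $\lambda$. Fix $z_0>0$ with $r(z_0)>\lambda$. For small $s$, the interval $J_s$ stays away from $1$, and $k_s(z)$ is comparable to $sz$ on $(0,z_0]$. Since $w$ is bounded on compact subsets of $[0,1)$, \eqref{avg} shows that $g$ is bounded.

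The same facts give a compact interval $J\subset(0,1)$ such that $\pi_s(J)\ge\frac12$ for all sufficiently small and all sufficiently large $s$. Choose a compact set $S\subset(0,\infty)$ containing all the remaining values of $s$ and all values of $-r'$ on $J$. For $s\notin S$ we have $g(s)\le\frac12(\sup g+\max_Sg)$. Hence $g$ attains its supremum $M$. In the same way it attains its infimum.

Suppose that $g(s)=M$. By \eqref{avg}, $R=M$ almost everywhere on $J_s$. So $r^2+Mz^2$ is constant there, and $s'=-r'(\lambda z_s)$ satisfies $z_{s'}=\lambda z_s$ and $g(s')=M$. Iterating, we find a sequence $s_i$ with $g(s_i)=M$ and $z_{s_i}\to0$. Then $s_i=Mz_{s_i}/r_{s_i}\to0$. Thus $J_{s_i}\supset(0,z_0)$ for large $i$, and $R=M$ almost everywhere on $(0,z_0)$.

The same argument gives $R=\inf g$ almost everywhere on $(0,z_0)$. Hence $g$ is constant, and so is $R$.

\subsection*{Condition (ii)}
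Now put $m(z)=r(z)^2-s^2z^2$ and $I(s)=\int_0^1m_+^{(n-2)/2}dz$. The condition says that $H(s)I(s)$ is constant. Let $k_s=z\,m^{(n-4)/2}$ on the interval $(0,\zeta_s)\subseteq(0,1)$ where $m>0$, and let $k_s=0$ elsewhere. Note that $\zeta_s\le1/s$, and that $\zeta_s\to1$ as $s\to0$.

Since $m(z)\ge s^2(\zeta_s^2-z^2)$ on $(0,\zeta_s)$, the function $I$ is continuously differentiable on $(0,\infty)$, also when $n=3$, and
\[-I'(s)=(n-2)s\int k_s\,z\,dz>0.\]
Therefore $H$ is differentiable. So the maximizer is unique, with $z_s=H'(s)=-HI'/I>0$ and $r_s=H-sH'$. It follows that
\[g(s)=\frac{s(I+sI')}{-I'}\le\frac{I}{(n-2)\int k_s\,z\,dz}.\]
On each compact subinterval of $(0,1)$, the kernel $k_s$ has a positive lower bound for small $s$. Hence $g$ is bounded near $s=0$. Since $-r'\le s$ on $(0,z_s)$, the function $R$ is bounded near $z=0$.

For $s>r(1)$ we have $m(\zeta_s)=0$, and an integration by parts gives
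\[I+sI'=(n-2)\int k_s\,w\,dz.\]
This is \eqref{avg}. As $\zeta_s\to0$ when $s\to\infty$, we see that $M=\sup g$ is finite. Since $g(s)\ge s\,r(1)$, this forces $r(1)=0$. So \eqref{avg} holds for all $s>0$, and $M>0$.

Suppose that $R<M$ on a set of positive measure. Then there is $c>0$ such that, for all small $s$,
\[(M-g(s))\int k_s\,z\,dz=\int k_s\,(Mz-w)\,dz\ge c .\]
Also $g(s)\int k_sz\,dz=\int k_sw\,dz\le I(s)\le1$. Thus $g(s)\le M/(1+c)$ for small $s$, and so $R\le M/(1+c)$ on an interval $(0,z_1)$.

Every measure $\pi_s$ gives positive mass to this interval, and for large $s$ it is concentrated there. Hence $g<M$ everywhere, and $g\le M/(1+c)$ outside a compact subset of $(0,\infty)$. Since $g$ is continuous, this contradicts $M=\sup g$. Therefore $R=M$ almost everywhere, and $K$ is an ellipsoid.\qed

\end{document}
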